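\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\Aut}{{\rm Aut}\,}
\newcommand{\NS}{{\rm NS}\,}
\newcommand{\Pic}{{\rm Pic}}

\title[Rational maps onto K3 surfaces]{A finiteness theorem of de Franchis--Severi type for rational maps onto K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

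\begin{document}

\begin{abstract}
We prove that a regular surface admits, up to automorphisms, only finitely many indecomposable rational maps of a given degree onto K3 surfaces (Theorem \ref{main}). Indecomposability is necessary, even for self-maps of a K3 surface which is a Mori dream space. We also show that an indecomposable map between K3 surfaces comes from a finite group action, or preserves genus one fibrations, or belongs to one of finitely many families in each degree (Theorem \ref{structure}). Both results follow from a bound for the branch curve which involves no polarization (Theorem \ref{branch}).
\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\C$, and surfaces are smooth and projective unless stated otherwise. A surface $X$ is regular if $H^0(X,\Omega_X^1)=0$. Let $\varphi : X \dashrightarrow Y$ be a dominant rational map of surfaces, of degree $d=[\C(X):\varphi^*\C(Y)] \ge 2$. We call $\varphi$ {\it indecomposable} if no field lies strictly between $\varphi^*\C(Y)$ and $\C(X)$. Every $\varphi$ is a composite of indecomposable maps. The {\it branch curve} of $\varphi$ is the reduced branch divisor of the normalization of $Y$ in $\C(X)$.

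A K3 surface $S$ is a Mori dream space exactly when $\Aut(S)$ is finite (\cite{AHL10}). Answering a question of Wandel, Oguiso \cite{Og14} showed that this finiteness need not pass to the Hilbert square of $S$. Here we ask how far automorphism groups control the {\it non-invertible} maps. The question makes sense for any source:

\begin{question}\label{question}
Does a surface admit only finitely many dominant rational maps of a given degree onto K3 surfaces, up to automorphisms of the source and the target?
\end{question}

The model is the case of curves. The function field of a curve has finitely many subfields of genus at least two, by de Franchis and Severi, and finitely many elliptic subfields of each index, by Tamme (see \cite{Ka86}). The first statement holds in every dimension for targets of general type (\cite{Ma83}, \cite{HM06}). There the canonical class of the target bounds the degree of the equations of the map. A K3 target gives no such bound, and the answer to Question \ref{question} is in fact negative (Remark \ref{sandwich}). Our main result says that it is affirmative for the indecomposable maps.

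\begin{theorem}\label{main}
Let $X$ be a regular minimal surface and let $d \ge 2$. There are finitely many rational maps $\varphi_i : X \dashrightarrow Y_i$ such that every indecomposable map of degree $d$ from $X$ onto a K3 surface $Y$ is of the form
$$\beta \circ \varphi_i \circ \alpha\,\, ,\,\, \alpha \in \Aut(X)\,\, ,\,\, \beta : Y_i \simeq Y\,\, .$$
Equivalently, up to $\Aut(X)$, only finitely many maximal subfields of index $d$ in $\C(X)$ are function fields of K3 surfaces.
\end{theorem}

For maps between K3 surfaces we obtain a description which is uniform over all K3 surfaces, of all Picard numbers.

\begin{theorem}\label{structure}
There is an absolute constant $C_0$ such that every indecomposable map $\varphi : X \dashrightarrow Y$ of degree $d$ between K3 surfaces satisfies one of the following:

(1) $\varphi$ is birationally equivalent to $Z/\Gamma' \to Z/\Gamma$, where $Z$ is a K3 or an abelian surface and $\Gamma' \subset \Gamma$ are finite groups of automorphisms preserving the $2$-form of $Z$;

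(2) $\varphi$ sends the fibers of a genus one fibration on $X$ to those of a genus one fibration on $Y$;

(3) $Y$ has a nef and big divisor $H$ such that the nef and big divisor $\varphi^*H$ satisfies $dH^2 \le (\varphi^*H)^2 \le C_0d^{22}$.

For each $d$, the maps in (3) form finitely many algebraic families.
\end{theorem}

As an application, we determine when there are infinitely many maps of a given degree.

\begin{corollary}\label{infinite}
Let $X$, $Y$ be K3 surfaces and let $d \ge 1$. There are infinitely many dominant rational maps $X \dashrightarrow Y$ of degree $d$ if and only if one of them factors through a K3 surface, possibly $X$ or $Y$, which is not a Mori dream space. In particular, a K3 surface of Picard number one has only finitely many dominant rational self-maps of each degree.
\end{corollary}

\begin{remark}\label{sandwich}
Let $S$ be a K3 surface with $\NS(S) \simeq U \oplus E_8^{\oplus 2}$. Then $\Aut(S)$ is finite (\cite{Ni83}). By Shioda's sandwich theorem (\cite{Sh06}), there are maps $S \dashrightarrow S' \dashrightarrow S$, both of degree two, where $S'$ is the Kummer surface of a product of elliptic curves. As $\Aut(S')$ is infinite (\cite{KK01}), $S$ has infinitely many self-maps of degree four. So indecomposability cannot be dropped from Theorem \ref{main}.
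\end{remark}

All these results rest on the following bound. The surface $X$ need not be regular here.

\begin{theorem}\label{branch}
Let $\varphi : X \dashrightarrow Y$ be an indecomposable map of degree $d$ from a surface onto a K3 surface, and let $R_1, \ldots, R_s$ be the components of its branch curve. Then $s$ and all the numbers $R_i \cdot R_j$ are bounded in terms of $X$ and $d$. If $X$ is a K3 surface, then
$$s \le 24d\,\, ,\,\, R_i \cdot R_j \le 72d^8+2\,\, .$$
\end{theorem}

The idea is as follows. On the Galois closure of $\varphi$, a polarization of $X$ has $d$ conjugates, which lie on a sphere in the N\'eron--Severi space. Two sheets which meet along a ramification curve define a divisor whose self-intersection is bounded below (Sections 2 and 3). If the branch curve were large, the Hodge index theorem would force the two corresponding points of the sphere to be very close. Indecomposability joins any two sheets by a chain of such pairs, so all $d$ points would be close. But their barycenter is the center of the sphere (Section 4).

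The use of the Hodge index theorem on a fiber product of branched covers is borrowed from Kulikov's work on Chisini's conjecture (\cite{Ku99}). The closest earlier results on K3 surfaces are those of Dedieu \cite{De09}. For self-maps in Picard number one, he bounded the depth of the resolution of indeterminacy, and also the number of base points when none is infinitely near. Section 2 extends these two estimates. Lattice-theoretic constraints on maps between K3 surfaces are studied in \cite{Ni91} and \cite{BSV17}.

We leave the following open.

\begin{question}\label{open}
Is every indecomposable map between K3 surfaces as in Theorem \ref{structure} (1) or (2)?
\end{question}

This contains the conjecture that a very general projective K3 surface has no self-map of degree greater than one (\cite{De09}). A proof of that conjecture is proposed in the preprint \cite{Ch10}, while it is listed as open in \cite[Problem 8]{JS26}. We neither use nor prove it.

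\section{The resolution of indeterminacy}

In Sections 2--4, $X$ is a minimal surface, $L$ is a very ample divisor on $X$, and $\varphi : X \dashrightarrow Y$ is a dominant map of degree $d \ge 2$ onto a K3 surface. A quantity is {\it bounded} if its absolute value is at most a constant depending only on $X$, $L$ and $d$.

Let $\omega$ be a non-zero regular $2$-form on $Y$. Since $\varphi^*\omega \not= 0$, the divisor $K_X$ is nef. Let $\tX$ be the minimal resolution of the normalization of $Y$ in $\C(X)$. We have morphisms
$$\sigma : \tX \to X\,\, ,\,\, g = \varphi \circ \sigma : \tX \to Y\,\, ,$$
where $\sigma$ is a composite of, say, $n$ point blow-ups. Let $e_1, \ldots, e_n$ be the total transforms of their exceptional curves. Put
$$K := {\rm div}(g^*\omega)\,\, ,\,\, a(G) := 1+{\rm ord}_G K$$
for an irreducible curve $G \subset \tX$. We call $G$ {\it exceptional} if $\sigma(G)$ is a point, and {\it contracted} if $g(G)$ is a point. A contracted curve is a component of $K$, and it satisfies $K \cdot G \ge 0$ by the minimality of the resolution. If $G$ is not contracted, then $a(G)$ is the ramification index of $g$ along $G$, so that $a(G) \le d$. Let $k$ be the number of exceptional curves which are not contracted.

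\begin{claim}\label{number}
$k \le 24d+h^0(\Omega_X^1)+h^0(\Omega_X^1(K_X))$.
\end{claim}

\begin{proof}
Put $\sF := g^*\Omega_Y^1$, and let $G \simeq \BP^1$ be one of the $k$ curves. The map $\sF|_G \to \Omega_G^1$ is non-zero. So $\sF|_G$ has a line bundle quotient of degree at most $-2$, and $H^1(G,\sF|_G) \not= 0$. The cokernel of $\sF \to \bigoplus_G \sF|_G$ has finite support, and $R^2\sigma_*=0$. Hence $R^1\sigma_*\sF$ surjects onto $\bigoplus_G H^1(G,\sF|_G)$, and
$$k \le h^0(R^1\sigma_*\sF) = \chi(\sigma_*\sF)-\chi(\sF)\,\, .$$
By the Riemann--Roch formula, $\chi(\sF)=2\chi(\sO_X)-24d \ge -24d$. The double dual $\sG$ of the torsion free sheaf $\sigma_*\sF$ agrees with $\varphi^*\Omega_Y^1$ outside a finite set. Thus $\sG \subset \Omega_X^1$ and $\sG \simeq \sG^{\vee}$. By Serre duality,
$$\chi(\sigma_*\sF) \le \chi(\sG) \le h^0(\sG)+h^0(\sG(K_X)) \le h^0(\Omega_X^1)+h^0(\Omega_X^1(K_X))\,\, .\qedhere$$
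\end{proof}

\begin{claim}\label{depth}
Every exceptional curve $G$ satisfies $2 \le a(G) \le d$. Moreover, $n \le (d-1)k$.
\end{claim}

\begin{proof}
The form $g^*\omega$ is the pullback of a regular form on $X$. So $a(G) \ge 2$, and blowing up a point of $G$ produces a curve with a strictly larger value of $a$. Every center of $\sigma$ belongs to a maximal chain of successive infinitely near centers. The last curve of such a chain is a $(-1)$-curve on $\tX$. It is therefore not contracted, and has $a \le d$. Hence there are at most $k$ maximal chains, each with at most $d-1$ members.
\end{proof}

\begin{claim}\label{components}
The number of components of $K$, their coefficients in $K$, and their intersection numbers with one another and with $\sigma^*L$ are bounded.
\end{claim}

\begin{proof}
The components of $K$ are the exceptional curves and the strict transforms of the components $C_i$ of $\sigma_*K \in |K_X|$. The number of the $C_i$, their coefficients and their degrees $L \cdot C_i$ are at most $L \cdot K_X$. So the $C_i$ lie in finitely many numerical classes, and their multiplicities at the centers of $\sigma$ are at most $L \cdot K_X$. Expressing each component of $K$ in terms of the $\sigma^*C_i$ and the $e_j$, we conclude by Claims \ref{number} and \ref{depth}.
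\end{proof}

The intersection matrix of the contracted curves is negative definite. So there is a unique $\Q$-divisor
$$M = \sigma^*L+\sum_{G\ {\rm contracted}} m_G G$$
orthogonal to all of them, and $m_G \ge 0$. Then $M$ is nef and $M^2 \ge L^2 \ge 1$. Put
\begin{equation}\label{constants}
c := K \cdot M\,\, ,\,\, N := 24d+K_X^2+c^2+\sum_{G\ {\rm contracted}} \frac{a(G)^2}{4}(2+K \cdot G)\,\, .
\end{equation}

\begin{claim}\label{cN}
$c$ and $N$ are non-negative and bounded. If $X$ is a K3 surface, then $c=0$, $N \le 18d^4$, and the branch curve has at most $24d$ components.
\end{claim}

\begin{proof}
The $m_G$ are bounded by Claim \ref{components} and Cramer's rule. This gives the first assertion. If $X$ is a K3 surface, then every component of $K$ is exceptional. So $M=\sigma^*L$ and $c=0$, and the branch curve has at most $k \le 24d$ components. For an exceptional curve, $2+K \cdot G=-G^2$, and each blow-up increases the sum of these numbers by at most $3$. Hence
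$$N \le 24d+\frac{3}{4}d^2n \le 24d+18d^3(d-1) \le 18d^4\,\, .\qedhere$$
\end{proof}

\section{Some properties of the double point scheme}

Let $b : W \to \tX \times \tX$ be the blow-up of the diagonal $\Delta_{\tX}$, and let $p_1, p_2 : W \to \tX$ be the projections. The exceptional divisor $E$ is the bundle of tangent lines of $\tX$. Put
$$h := (g \circ p_1, g \circ p_2) : W \to Y \times Y\,\, .$$
The ideal of $h^{-1}(\Delta_Y)$ is the product of the ideal of $E$ and the ideal of a closed subscheme $D \subset W$, the double point scheme of $g$. Locally $D$ is defined by two equations.

The set $D \setminus E$ is contained in $\tX \times_Y \tX$. The set $D \cap E$ consists of the tangent lines killed by $dg$, so it lies over the support of $K$. Both have dimension at most two. Hence $D$ is a local complete intersection of pure dimension two. Since $g$ has only finitely many positive-dimensional fibers, every component $V$ of $D$ is one of the following:

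(i) a component which dominates $Y$;

(ii) the strict transform of $G \times G'$, for contracted curves $G$ and $G'$;

(iii) the part of $E$ over a contracted curve $G$.

We call the components in (i) {\it horizontal}. They have multiplicity one in the cycle $[D]$ and are not contained in $E$. The goal of this section is:

\begin{proposition}\label{double}
Every horizontal component $V$ satisfies
$$0 \le E \cdot p_1^*M \cdot V \le c\,\, ,\,\, E^2 \cdot V \ge -N\,\, .$$
\end{proposition}

We first compute the sums over all components.

\begin{claim}\label{total}
$E \cdot p_1^*M \cdot [D]=c$ and $E^2 \cdot [D]=-24d-K^2+c_2(\tX)$.
\end{claim}

\begin{proof}
The normal bundle $T_Y$ of $\Delta_Y$ has $c_1=0$. So the residual intersection formula (\cite[Thm. 9.2]{Fu98}) reads
$$[D] = h^*[\Delta_Y]+E^2\,\, .$$
The Segre class of the diagonal is $b_*(E-E^2+E^3-E^4)=c(T_{\tX})^{-1} \cap [\Delta_{\tX}]$. That is,
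$$b_*E=0\,\, ,\,\, b_*E^2=-[\Delta_{\tX}]\,\, ,\,\, b_*E^3=K\,\, ,\,\, E^4=c_2(\tX)-K^2\,\, ,$$
where $K$ is viewed as a cycle on $\Delta_{\tX}$. Both equalities follow from the projection formula and $[\Delta_{\tX}] \cdot (g \times g)^*[\Delta_Y]=c_2(g^*T_Y)=24d$.
\end{proof}

\begin{claim}\label{multiplicity}
Let $G$ be a contracted curve. The strict transform of $G \times G$ and the part of $E$ over $G$ each have multiplicity at most $a(G)^2/4$ in $[D]$.
\end{claim}

\begin{proof}
Take analytic coordinates $(y_1,y_2)$ centered at $g(G)$. Near a general point of $G$, choose coordinates $(t,u)$ with $G=\{u=0\}$ and $g^*y_1=u^m$. Write $g^*y_2=\sum_{j \ge 1} c_j(t)u^j$, and let $r$ be the least index for which $c_r$ is not constant. After moving to a point where $c_r' \not= 0$ and changing $t$, we have
$$g(t,u)=(u^m,\ \theta(u)+u^rt)\,\, ,$$
where $\theta$ is a polynomial of degree less than $r$. Computing the Jacobian gives $a(G)=m+r$. So it suffices to bound both multiplicities by $mr$. As $D$ is a local complete intersection, we may compute them on a general transversal slice.

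Let $(t',u')$ be the same coordinates on the second factor. For general fixed $t \not= t'$, the first equation $u'^m=u^m$ of $D$ defines the $m$ lines $u'=\zeta u$, where $\zeta^m=1$. On each line the second equation is
$$\theta(\zeta u)-\theta(u)+(\zeta^rt'-t)u^r=0\,\, ,$$
which has order at most $r$ at $u=0$. So the first multiplicity is at most $mr$.

Next, use the chart $(t,u,\epsilon,v)$ of $W$ in which $t'=t+\epsilon$ and $u'=u+v\epsilon$. The part of $E$ over $G$ is $\{u=\epsilon=0\}$, and the equations of $D$ are the two components of $(g(t',u')-g(t,u))/\epsilon$. Fix general $t$ and $v$. The first equation defines the $m-1$ lines $u'=\zeta u$ with $\zeta^m=1$ and $\zeta \not= 1$. On such a line $\epsilon=(\zeta-1)u/v$, and the second equation is
$$\frac{\theta(\zeta u)-\theta(u)+(\zeta^r-1)tu^r+\zeta^r\epsilon u^r}{\epsilon}=0\,\, .$$
The coefficient of $u^r$ on the left is $\zeta^r \not= 0$. So the second multiplicity is at most $(m-1)r$.
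\end{proof}

\begin{claim}\label{vertical}
For $V$ as in (ii), we have $E^2 \cdot V \le 2$ if $G=G'$, and $E^2 \cdot V \le 0$ if $G \not= G'$. For $V$ as in (iii), we have $E^2 \cdot V=K \cdot G$.
\end{claim}

\begin{proof}
In (ii), pull the ideal of $\Delta_{\tX}$ back to the product of the normalizations of $G$ and $G'$. It becomes $\sO(-\Delta) \cdot J$, where $J$ has finite colength, and $\Delta$ is the diagonal if $G=G'$ and zero otherwise. On a resolution of $J$, the pullback of $E$ is the pullback of $\Delta$ plus an exceptional divisor. Hence $E^2 \cdot V \le \Delta^2$, which gives the assertion. In (iii), $\sO(E)|_V$ is the tautological subbundle of $T_{\tX}|_G$. Its square is $-\deg T_{\tX}|_G=K \cdot G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{double}]
Put $c_V := E \cdot p_1^*M \cdot V$. If $V$ is not horizontal, then $p_1(V)$ is a contracted curve, so $c_V=0$. If $V$ is horizontal, then $c_V \ge 0$, since $M$ is nef and $V \not\subset E$. By Claim \ref{total}, $\sum_V c_V=c$. This proves the first assertion.

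For horizontal $V$ we have $(p_1^*M)^2 \cdot V \ge 1$. So the Hodge index theorem on a resolution of $V$ gives $E^2 \cdot V \le c_V^2$. Thus the horizontal components other than a given one contribute at most $c^2$ to $E^2 \cdot [D]$. By Claims \ref{multiplicity} and \ref{vertical}, the non-horizontal components contribute at most the sum over $G$ in (\ref{constants}). Finally, $E^2 \cdot [D] \ge -24d-K_X^2$ by Claim \ref{total}, because $K^2 \le K_X^2$ and $c_2(\tX) \ge 0$. The second assertion follows.
\end{proof}

\section{Proof of Theorem \ref{branch}}

We may assume that $X$ is minimal, and we now suppose that $\varphi$ is indecomposable. Consider the nef and big integral divisor
$$A := g_*M = g_*\sigma^*L$$
on $Y$. We have no bound for $A^2$. We can nevertheless bound the branch curve relative to $A$.

\begin{proposition}\label{key}
Every component $R_i$ of the branch curve satisfies
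$$R_i \cdot A \le \lambda\sqrt{A^2}\,\, ,\,\, \mbox{where}\,\, \lambda := 4d^3c+d^2\sqrt{2N}\,\, .$$
\end{proposition}

We begin by attaching a horizontal component to $R_i$.

\begin{claim}\label{choice}
There is a horizontal component $V$ such that $E \cdot p_1^*g^*A \cdot V \ge R_i \cdot A$.
\end{claim}

\begin{proof}
Near a general point of a ramification curve over $R_i$, we can write $g(t,u)=(t,u^e)$ with $e \ge 2$. Let $\zeta \not= 1$ be an $e$-th root of unity. The pairs $((t,u),(t,\zeta u))$ lie on a horizontal component $V$. The effective Cartier divisor $E|_V$ contains a curve which maps onto $R_i$, and $A$ is nef.
\end{proof}

Fix this $V$, and let $\delta \le d^2$ be the degree of $V \to Y$. Let $\Gamma$ be the Galois group of the Galois closure of $\C(X)/\C(Y)$. Let $\Sigma$ be the set of the $d$ embeddings of $\C(X)$ into this closure over $\C(Y)$. Indecomposability means that $\Gamma$ acts primitively on $\Sigma$.

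Choose a smooth projective model $Z$ of the Galois closure on which $\Gamma$ acts biregularly. We may assume that the maps $\pi_x : Z \to \tX$ for $x \in \Sigma$, and $(\pi_x,\pi_y) : Z \to W$ for $x \not= y$, are morphisms. Put $\pi := g \circ \pi_x$, which does not depend on $x$. On $\NS(Z) \otimes \R$ we use the form
$$(\xi,\xi') := \frac{\xi \cdot \xi'}{|\Gamma|}\,\, .$$
Set
$$M_x := \pi_x^*M\,\, ,\,\, F := \frac{1}{d}\pi^*A\,\, ,\,\, v_x := M_x-F\,\, .$$
The projection formula gives $(M_x,F)=(F,F)=A^2/d^2>0$. Thus $v_x \in F^{\perp}$. By the Hodge index theorem, $F^{\perp}$ is a Euclidean space for the norm $|v|^2 := -(v,v)$. The group $\Gamma$ acts on it by isometries and permutes the $v_x$ transitively. Their common norm $\rho$ satisfies
$$\rho^2=(F,F)-(M_x,M_x) \le (F,F)\,\, .$$

\begin{claim}\label{barycenter}
$\sum_{x \in \Sigma} v_x=0$.
\end{claim}

\begin{proof}
Outside a finite subset of $Y$, the map $\pi$ is a finite Galois cover. There the divisors $\sum_x M_x$ and $\pi^*g_*M$ coincide. So their difference is supported on $\pi$-exceptional curves. It is orthogonal to all these curves by the definition of $M$. Hence it is zero.
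\end{proof}

\begin{claim}\label{gap}
Put $\eta := 1/(2d^2)$. For $x \not= y$, the vector $w := (v_x+v_y)/2$ satisfies $|w|^2 \le (1-\eta)(F,F)$.
\end{claim}

\begin{proof}
Consider the graph on $\Sigma$ with edges $\{\gamma x,\gamma y\}$ for $\gamma \in \Gamma$. Its connected components form a $\Gamma$-invariant partition, so it is connected by primitivity. Hence $|v_x-v_z| \le d|v_x-v_y|$ for all $z \in \Sigma$. By Claim \ref{barycenter}, the mean of $|v_x-v_z|^2$ over $z$ is $2\rho^2$. It follows that $|v_x-v_y|^2 \ge 2\rho^2/d^2$, and
$$|w|^2=\rho^2-\frac{1}{4}|v_x-v_y|^2 \le (1-\eta)\rho^2\,\, .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Choose $x \not= y$ such that $(\pi_x,\pi_y)$ maps $Z$ onto $V$. This map has degree $|\Gamma|/\delta$. Let $B$ be the pullback of $E$ to $Z$, and put $\tau := \delta(B,F)$. Note that $p_1=p_2$ on $E$. By Proposition \ref{double} and Claim \ref{choice},
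$$(B,B) \ge -\frac{N}{\delta}\,\, ,\,\, (B,M_x)=(B,M_y)=\frac{c_V}{\delta}\,\, ,\,\, \tau \ge \frac{R_i \cdot A}{d}\,\, ,$$
where $0 \le c_V \le c$. Let $B_0$ be the orthogonal projection of $B$ to $F^{\perp}$. Since $(M_x+M_y)/2=F+w$, we have
$$(B_0,w)=\frac{c_V-\tau}{\delta}\,\, ,\,\, |B_0|^2 \le \frac{\tau^2}{\delta^2(F,F)}+\frac{N}{\delta}\,\, .$$
The Cauchy--Schwarz inequality and Claim \ref{gap} now give
$$(\tau-c_V)^2 \le (1-\eta)\bigl(\tau^2+\delta N(F,F)\bigr)\,\, .$$
As $\delta(F,F) \le A^2$, this implies $\eta\tau^2 \le 2c\tau+NA^2$. Therefore
$$\tau \le \frac{2c}{\eta}+\sqrt{\frac{NA^2}{\eta}} = 4d^2c+d\sqrt{2NA^2}\,\, .$$
We conclude by $R_i \cdot A \le d\tau$ and $A^2 \ge 1$.
\end{proof}

We can now prove Theorem \ref{branch}. The bounds for $s$ are contained in Claims \ref{components} and \ref{cN}. Write
$$R_i=\lambda_i\frac{A}{\sqrt{A^2}}+r_i\,\, ,\,\, r_i \cdot A=0\,\, .$$
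Then $0 \le \lambda_i \le \lambda$ by Proposition \ref{key}. An irreducible curve on a K3 surface has square at least $-2$, so $-r_i^2 \le \lambda^2+2$. Since $A^{\perp}$ is negative definite,
$$-2 \le R_i \cdot R_j \le 2\lambda^2+2\,\, .$$
By Claim \ref{cN}, $\lambda$ is bounded, and $\lambda \le 6d^4$ if $X$ is a K3 surface. This proves Theorem \ref{branch}.

\section{Proof of Theorem \ref{structure}}

We keep the notation of Section 2. Let $R=\sum_i R_i$ be the branch curve, and write $\varphi^*H := \sigma_*g^*H$ for a divisor $H$ on $Y$. The next two claims hold for any minimal $X$, and will be used again in Section 6.

\begin{claim}\label{trichotomy}
One of the following holds:

(a) the intersection matrix of $R$ is negative definite;

(b) $R$ is contained in fibers of a genus one fibration on $Y$;

(c) there is a nef and big divisor $\sum_i h_iR_i$ with integers $0 \le h_i \le 2^{19}$.
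\end{claim}

\begin{proof}
Let $R=P+Q$ be the Zariski decomposition, so that $P$ is nef, $0 \le P \le R$ and $P \cdot Q=0$. If $P=0$, we have (a). If $P \not= 0$ and $P^2=0$, then $P$ is proportional to the fiber class of a genus one fibration, and $P \cdot R=0$. This is (b). Suppose that $P^2>0$. The support of $Q$ is a negative definite configuration of at most $19$ curves of square $-2$. Its discriminant $m$ is at most $2^{19}$ by Hadamard's inequality. Then $mQ$ is integral, and $mP$ is as in (c).
\end{proof}

\begin{claim}\label{pullback}
Let $H$ be a nef and big divisor on $Y$. Then $\varphi^*H$ is nef and big, and
$$K_X \cdot \varphi^*H \le d\,H \cdot R\,\, ,\,\, dH^2 \le (\varphi^*H)^2 \le dH^2+(d\,H \cdot R)^2\,\, .$$
\end{claim}

\begin{proof}
On surfaces, the pushforward of a nef divisor by a birational morphism is nef. Write $g^*H=\sigma^*\varphi^*H-\sum_j \mu_je_j$, where $\mu_j=g^*H \cdot e_j \ge 0$. Since $g_*K \le dR$,
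$$K_X \cdot \varphi^*H+\sum_j \mu_j = K \cdot g^*H \le d\,H \cdot R\,\, .$$
All terms on the left are non-negative, and $(\varphi^*H)^2=dH^2+\sum_j \mu_j^2$.
\end{proof}

Now let $X$ be a K3 surface and let $\varphi$ be indecomposable.

In case (a), contract $R$ to obtain a surface $\overline{Y}$ with Du Val singularities. The normalization of $\overline{Y}$ in the Galois closure is \'etale over $\overline{Y}$ in codimension one. So it has Du Val singularities and trivial canonical sheaf. Its minimal resolution is then a K3 or an abelian surface, on which the Galois group acts preserving the pullback of $\omega$. This is (1).

In case (b), every exceptional curve is a component of $K$, so $g$ maps it to a point or into $R$. Hence the composite $\tX \to Y \to \BP^1$ descends to a morphism $X \to \BP^1$. Its Stein factorization is a genus one fibration, since $K_X=0$. This is (2).

In case (c), put $H := \sum_i h_iR_i$. By Theorem \ref{branch}, $H^2$ and $H \cdot R$ are at most an absolute constant times $d^{10}$. So Claim \ref{pullback} gives (3).

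Finally, K3 surfaces with a nef and big divisor of bounded square form finitely many families. In (3), the system $|3H|$ defines a birational morphism, so $\varphi$ is determined by a tuple of sections of $3\varphi^*H$ of bounded length. This proves the last assertion of Theorem \ref{structure}.

\section{Proof of Theorem \ref{main} and Corollary \ref{infinite}}

Let $X$ be a regular minimal surface. We consider all indecomposable maps $\varphi : X \dashrightarrow Y$ of degree $d$ onto K3 surfaces, and we may assume that one exists. Then $X$ is a K3 surface, or has Kodaira dimension one or two.

We use two facts about a K3 surface $S$.

(F1) Only finitely many K3 surfaces, up to isomorphism, have transcendental lattice Hodge isometric to that of $S$ (\cite[Sect. 5]{BM01}).

(F2) The nef cone of $S$ contains a rational polyhedral cone $\Pi$ such that every nef divisor class can be moved into $\Pi$ by $\Aut(S)$ (\cite{St85}).

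It follows from (F2) that the nef divisor classes $P$ with $0<P^2 \le m$ form finitely many orbits. Indeed, move $P$ into $\Pi$ and write $P=\sum_i n_iP_i$ in terms of finitely many non-zero generators $P_i$ of the monoid $\Pi \cap \NS(S)$. Then $P \cdot P_i \ge 1$ by the Hodge index theorem, so $\sum_i n_i \le m$.

\begin{claim}\label{targets}
There are finitely many possibilities for $Y$, up to isomorphism.
\end{claim}

\begin{proof}
Let $\Lambda_X$ be the orthogonal complement of $\NS(X)$ in $H^2(X,\Z)/{\rm torsion}$. Define $\Lambda_Y$ in the same way, and identify $\Lambda_{\tX}$ with $\Lambda_X$. Then $p := g^*g_*$ is a self-adjoint Hodge endomorphism of $\Lambda_X$ with $p^2=dp$. It commutes with the Weil operator, so it has operator norm $d$ for the positive definite Hodge metric. Being integral, $p$ lies in a finite set. Moreover,
$$d\,g^*\Lambda_Y \subset p(\Lambda_X) \subset g^*\Lambda_Y\,\, .$$
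So there are finitely many possibilities for $g^*\Lambda_Y$. This is the Hodge lattice $\Lambda_Y$ with its form multiplied by $d$, and (F1) applies.
\end{proof}

{\it We may therefore fix $Y$ and a very ample divisor $H$ on $Y$.} From now on, bounds may also depend on $Y$ and $H$.

\begin{claim}\label{movetarget}
After composing $\varphi$ with an automorphism of $Y$, the number $H \cdot R$ is bounded.
\end{claim}

\begin{proof}
By Theorem \ref{branch}, it suffices to move the classes of all the $R_i$ simultaneously into a fixed finite set.

In cases (a) and (b) of Claim \ref{trichotomy}, there is a non-zero nef divisor $P$ with $P \cdot R=0$. Move $P$ into $\Pi$ and write $P=\sum_i n_iP_i$ as above. Then $R$ is orthogonal to one of the finitely many $P_i$. The irreducible curves orthogonal to a non-zero nef divisor lie in finitely many classes: they form a negative definite configuration if the divisor is big, and they are the fiber components of a genus one fibration otherwise.

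In case (c), put $P := \sum_i h_iR_i$. By Theorem \ref{branch}, $P^2$ and the $P \cdot R_i$ are bounded. So we can move $P$ into a fixed finite set. Since $P^2>0$ and $R_i^2 \ge -2$, the Hodge index theorem leaves finitely many possible classes for $R_i$.
\end{proof}

\begin{claim}\label{movesource}
After also composing $\varphi$ with an automorphism of $X$, the class $L' := \varphi^*H$ lies in a fixed finite subset of $\Pic(X)$.
\end{claim}

\begin{proof}
By Claims \ref{pullback} and \ref{movetarget}, $L'$ is nef and big, and $L'^2$ and $K_X \cdot L'$ are bounded. As $X$ is regular, $\Pic(X)$ is finitely generated, so we may work with numerical classes. If $X$ is a K3 surface, we apply (F2). If $X$ is of general type, we apply the Hodge index theorem to $K_X$.

In the remaining case, $X$ has a genus one fibration over $\BP^1$, and $K_X$ is numerically a positive multiple of the fiber class $f$. So $m := L' \cdot f$ is positive and bounded, and we may fix it. Let $X_0$ be the generic fiber. The group $\Pic^0(X_0)$ of line bundles of degree zero is finitely generated, being a subquotient of $\Pic(X)$. It acts on $X_0$ by translations, and hence on the minimal surface $X$ by automorphisms. Translation by $\xi$ changes a class of degree $m$ by $\pm m\xi$. So we can move $L'|_{X_0}$ into a finite set.

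Also, $0 \le L' \cdot \Theta \le m$ for each component $\Theta$ of a reducible fiber. By Zariski's lemma, two classes with the same restriction to $X_0$ and the same degrees on all $\Theta$ differ numerically by a rational multiple of $f$. If their squares also agree, this multiple is zero.
\end{proof}

\begin{claim}\label{rigid}
For a fixed $L'$, only finitely many dominant maps $\varphi : X \dashrightarrow Y$ satisfy $\varphi^*H=L'$.
\end{claim}

\begin{proof}
Embed $Y \subset \BP^r$ by $|H|$. Each such $\varphi$ is given by $r+1$ sections of $L'$. The tuples of sections which define a dominant map to $Y$ form a locally closed subset of $\BP(H^0(X,L')^{r+1})$. It suffices to show that the map is constant along every irreducible curve in this subset.

Let $C$ be the smooth projective model of such a curve, and let $\Phi : X \times C \dashrightarrow Y$ be the resulting map. The form $\Phi^*\omega$ is regular. Since $X$ has no non-zero regular $1$-form, the K\"unneth formula shows that $\Phi^*\omega$ is pulled back from $X$. At a general point $\Phi$ is a submersion, so the kernel of $\Phi^*\omega$ equals the kernel of $d\Phi$. Hence $d\Phi$ kills the tangent direction of $C$, and general points of the curve define the same map. Defining a given map is a closed condition on the tuples, so all points of the curve define that map.
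\end{proof}

Theorem \ref{main} follows from Claims \ref{targets}--\ref{rigid}.

\begin{proof}[Proof of Corollary \ref{infinite}]
Recall that a K3 surface is a Mori dream space if and only if its automorphism group is finite. Suppose that a map of degree $d$ factors as $\psi \circ \chi$ through a K3 surface $S$ with $\Aut(S)$ infinite. The assignment $\alpha \mapsto \psi \circ \alpha \circ \chi$ on $\Aut(S)$ has fibers of cardinality at most $\deg\psi$. So there are infinitely many maps of degree $d$.

Conversely, suppose that maps of degree $d$ exist and that none factors in this way. In particular, $\Aut(X)$ is finite, which settles the case $d=1$. We argue by induction on $d$. A map of degree $d>1$ is a composite $\psi \circ \chi$, where $\chi : X \dashrightarrow S$ is indecomposable and $S$ is minimal. Since $S$ lies between two K3 surfaces, it has $\kappa=q=0$ and $p_g=1$, so it is a K3 surface. By assumption $\Aut(S)$ is finite. Hence Theorem \ref{main} leaves finitely many possibilities for $(S,\chi)$. For each of them, the maps $S \dashrightarrow Y$ of degree $d/\deg\chi$ satisfy the same assumption. So there are finitely many $\psi$ by induction.

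Finally, a dominant map between K3 surfaces identifies their rational transcendental Hodge structures, as these are irreducible. It therefore preserves the Picard number. A K3 surface of Picard number one has finite automorphism group, and the last assertion follows.
\end{proof}

\end{document}
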